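\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\newcommand{\IR}{\mathbb{R}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\pp}{\mathbf{p}}
\newcommand{\qq}{\mathbf{q}}
\newcommand{\eps}{\varepsilon}
\newcommand{\td}[1]{\widetilde{#1}}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\RCD}{RCD}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\DIV}{div}
\DeclareMathOperator{\supp}{supp}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem*{Claim1}{Claim 1}
\newtheorem*{Claim2}{Claim 2}
\numberwithin{equation}{section}

\title{Fundamental groups of the regular parts of singular spaces}
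\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the regular part of a non-collapsed limit of Einstein manifolds has finite local fundamental group at every point, and that the regular part of the singular shrinking soliton modeling a tangent flow of a Ricci flow has finite fundamental group. In both cases the order of the group is at most the reciprocal of the density, which is sharp. The first statement is the Riemannian counterpart of the theorems of Braun and Xu--Zhuang on klt singularities.

Both results follow from a covering theorem: if a lower Ricci curvature bound holds away from a set of codimension greater than two, then the completion of every covering of the complement of this set is an RCD space. The covering may have infinitely many sheets, and nothing is assumed about its branching.
\end{abstract}

\maketitle
\tableofcontents

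\section{Introduction and statement of the main results}

\subsection{Introduction}
Non-collapsed limits of Einstein manifolds, and the shrinking solitons that model singularities of Ricci flows, consist of an incomplete Riemannian manifold $\RR$ and a singular set of codimension at least four (see \cite{CC,CN,Bam20}). Much of the topology of such a space is only visible in $\RR$. For example, if $\Gamma$ acts freely on $S^3$, then the cone $\IR^4/\Gamma$ is contractible, but $\pi_1(\RR)=\Gamma$. The group $\pi_1(\RR)$ governs the flat bundles over $\RR$ and the components of its holonomy group. It also carries information about the smooth objects from which the limit arose: Bamler showed that the fundamental group of a non-collapsed ancient Ricci flow is a quotient of $\pi_1(\RR)$, where $\RR$ is the regular part of any tangent flow at infinity (see \cite{Bam21}).

The theorems of Myers and Wylie \cite{Wyl} for complete manifolds lead to the following two questions.
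\begin{enumerate}[label=(\Alph*)]
\item Does the regular part of a non-collapsed Einstein limit have finite local fundamental group at every singular point?
\item Does the regular part of a singular shrinking soliton have finite fundamental group?
\end{enumerate}

The algebraic version of (A), for klt singularities, goes back to a conjecture of Koll\'ar. It was proved by Braun \cite{Bra}, following work of Xu \cite{Xu}, and Xu and Zhuang \cite{XZ} bounded the order of the group in terms of the normalized volume. By \cite{DS}, these theorems apply to limits of polarized K\"ahler--Einstein manifolds. Their proofs rely on the minimal model program. As far as we know, both questions have remained open outside of K\"ahler geometry and the orbifold case, even for limits of manifolds with holonomy $G_2$.

The classical argument applies volume comparison to the universal cover $\td\RR$. Since $\td\RR$ is incomplete, this requires its metric boundary to be negligible. But if a local fundamental group is infinite, then arbitrarily small balls around a boundary point of $\td\RR$ have infinite volume. So the known forms of comparison geometry on singular spaces can only be used once the local finiteness is known.

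In this paper we answer both questions affirmatively, in all dimensions and with sharp bounds. We do so by proving estimates on $\td\RR$ that only use the smallness of the singular set in the base.

\subsection{Finiteness of fundamental groups}
Our answer to (A) needs neither the Einstein equation nor a smooth approximation. We state it for non-collapsed RCD spaces; see subsection \ref{subsec:term} for the terminology. Denote by $v_{-\kappa}(r)$ the volume of an $r$-ball in the $n$-dimensional model space of curvature $-\kappa$.

\begin{Theorem}[local finiteness] \label{Thm:local}
For any $n\geq2$ and $0<\theta\leq1$ there is an $\eps=\eps(n,\theta)>0$ with the following property.

Let $X$ be a non-collapsed $\RCD(-(n-1)r^{-2},n)$ space and let $S\subset X$ be a closed subset with $\dim_{\HH}S<n-2$. Assume that $x\in X$ satisfies
\[ \HH^n(B(x,r))\geq\theta\, v_{-r^{-2}}(r). \]
Then $B(x,\eps r)\setminus S$ is connected and the image of
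\[ \pi_1\big(B(x,\eps r)\setminus S\big)\longrightarrow\pi_1\big(B(x,r)\setminus S\big) \]
has at most $1/\theta$ elements.
\end{Theorem}

Define the local fundamental group $\pi_1^{\loc}(\RR,x)$ of $\RR=X\setminus S$ to be the inverse limit of the groups $\pi_1(B(x,r)\cap\RR)$ as $r\to0$, with basepoints chosen along a curve in $\RR$ that converges to $x$. Let $\Theta(x)=\lim_{r\to0}\HH^n(B(x,r))/(\omega_nr^n)$ be the volume density.

\begin{Corollary}[Einstein limits] \label{Cor:Einstein}
Let $X$ be a non-collapsed pointed Gromov--Hausdorff limit of complete $n$-manifolds with $|{\Ric}|\leq n-1$ and let $\RR\subset X$ be its regular part. Then
\[ \big|\pi_1^{\loc}(\RR,x)\big|\leq\frac1{\Theta(x)}\qquad\text{for all}\qquad x\in X. \]
\end{Corollary}

Equality holds at every orbifold point. Next, we have the following global statement.

\begin{Theorem}[Myers and Cheeger--Gromoll theorems] \label{Thm:global}
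Let $X$ be a compact, non-collapsed $\RCD(K,n)$ space, $n\geq2$, and let $S\subset X$ be a closed subset with $\dim_{\HH}S<n-2$. Set $\Gamma:=\pi_1(X\setminus S)$.
\begin{enumerate}[label=(\alph*)]
\item If $K=n-1$, then $|\Gamma|\leq\HH^n(S^n)/\HH^n(X)$. In the case of equality, $X$ is isometric to a quotient $S^n/\Gamma$.
\item If $K=0$, then $\Gamma$ contains $\IZ^k$ with finite index for some $0\leq k\leq n$.
\end{enumerate}
\end{Theorem}

Lastly, we answer (B).

\begin{Theorem}[singular shrinking solitons] \label{Thm:soliton}
Let $(\RR,g)$ be a connected Riemannian $n$-manifold with scalar curvature $R\geq0$ and let $f\in C^\infty(\RR)$ satisfy
\[ \Ric+\nabla^2f=\tfrac12g,\qquad R+|\nabla f|^2=f. \]
Assume that the completion $X=\RR\sqcup S$ is locally compact and that there is a $\pp>2$ such that for every bounded $B\subset\RR$
\begin{equation} \label{eq:tube}
\big|\{d(\cdot,S)<s\}\cap B\big|\leq C_Bs^{\pp}\qquad\text{for all}\qquad 0<s<1.
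\end{equation}
Then $\pi_1(\RR)$ is finite and
\[ |\pi_1(\RR)|\leq e^{-\mu},\qquad\text{where}\qquad e^{\mu}:=(4\pi)^{-n/2}\int_\RR e^{-f}dg. \]
\end{Theorem}

These assumptions hold, for any $2<\pp<4$, on the time $-1$ slice of every tangent flow of a non-collapsed limit of closed Ricci flows, and $\mu$ is then the Nash entropy. See \cite[Theorem 2.18]{Bam20}, \cite[Theorem 8.22]{FL} and the summary in \cite[section 2]{LW}. This includes the tangent flows at the first singular time of any Ricci flow on a closed manifold. For complete solitons the theorem follows from \cite{Wyl,Yok}. Equality is attained by the Gaussian soliton on $\IR^n/\Gamma$ if $n\geq3$ and $\Gamma$ acts freely on $S^{n-1}$.

The number $2$ in our codimension assumptions cannot be lowered. Indeed, the regular part of the product of $\IR^{n-2}$ with a flat two-dimensional cone of angle less than $2\pi$ has fundamental group $\IZ$.

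\subsection{Coverings of the regular part}
The previous results are consequences of the next theorem. The condition of $\qq$-completeness, see Definition \ref{Def:qcomplete}, expresses that the missing points have zero $\qq$-capacity.

\begin{Theorem}[Covering Theorem] \label{Thm:cover}
Let $K\in\IR$, $1<N\leq\infty$ and let $\RR$ be a locally $\RCD(K,N)$ space that is $\qq$-complete for some $2<\qq<\infty$. Consider any connected covering $\pi:\td\RR\to\RR$, equipped with the lifted length metric and measure. Then the completion $\td X$ of $\td\RR$, with the measure extended by zero, is an $\RCD(K,N)$ space. In particular, bounded subsets of $\td\RR$ have finite measure.
\end{Theorem}

The closest earlier result is due to Fu, Guo, Song and Wang \cite{FGSW}. They prove this conclusion for the universal cover of the regular locus of a projective klt Calabi--Yau variety and deduce the corresponding case of Theorem \ref{Thm:global}(b). Their proof takes Braun's theorem as an input and uses K\"ahler metrics on a resolution. In our approach local finiteness is a consequence. If $\RR$ is complete and $N<\infty$, then Theorem \ref{Thm:cover} is due to Mondino and Wei \cite{MW}. The ramified orientation double cover was treated by Brena, Bru\`e and Pigati \cite{BBP} for Ricci limits, and by Deng and Pigati \cite{DP} for three-dimensional RCD spaces.

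The proof builds on an idea from Bamler's structure theory of singular spaces (see \cite[sections 5, 6]{Bam17}). There a gradient estimate is derived without any curvature condition on the singular set. One applies Bochner's formula on the regular part to a low power of the gradient, namely $|\nabla u|^{1+2\alpha}$. The error from cutting off the singular set then vanishes if the codimension is greater than $2$ plus this power. The refined Kato inequality lowers the resulting threshold from $3$ to $3-\frac1{n-1}$ (see \cite{DWWW,AS}), and such gradient estimates lead to the RCD condition as in \cite{Hon}. We modify this argument in two ways.

First, we change the equation wherever the gradient is large, so that its flux only grows like $|\nabla u|^{\eps}$. The power that appears in the cutoff error becomes $2\eps$, which makes any codimension greater than $2$ sufficient. The resulting estimate shows that the change never takes effect.

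Second, we do not solve this equation on $\td\RR$, where the cutoff error would have to be summed over infinitely many sheets. Instead, we attach an independent random sign to each sheet and solve it on the resulting flat bundle of probability spaces over $\RR$. On this bundle the cutoff error is an average, and it is as small as in the base. The function on $\td\RR$ is recovered as the correlation of the solution with the signs. For a normal covering this amounts to replacing the deck group by its Bernoulli shift, a device familiar from measured group theory.

\subsection{Terminology} \label{subsec:term}
Let $(X,d,\mm)$ be a complete, separable metric space with a Borel measure of full support that is finite on bounded sets. We write $|\nabla u|$ for the minimal weak upper gradient of $u\in W^{1,2}(X)$. If $W^{1,2}(X)$ is a Hilbert space, then $\triangle$ denotes the associated Laplacian and $D(\triangle)\subset L^2$ its domain. We will use the following form of the RCD condition. Its equivalence with the definition by optimal transport is proved in \cite{AGS15,EKS,CMi,Li}.

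\begin{Definition}[RCD space] \label{Def:RCD}
We call $(X,d,\mm)$ an \emph{$\RCD(K,N)$ space} if:
\begin{enumerate}[label=(\arabic*)]
\item $\mm(B(p,r))\leq Ce^{Cr^2}$ for some $p\in X$, $C<\infty$ and all $r>0$.
\item $W^{1,2}(X)$ is a Hilbert space.
\item Every $u\in W^{1,2}(X)$ with $|\nabla u|\leq1$ has a $1$-Lipschitz representative.
\item If $u,\varphi\in D(\triangle)$, $\triangle u\in W^{1,2}$, $\varphi\geq0$ and $\varphi,\triangle\varphi\in L^\infty$, then
\[ \frac12\int|\nabla u|^2\triangle\varphi\geq\int\varphi\Big(\frac{(\triangle u)^2}N+\langle\nabla u,\nabla\triangle u\rangle+K|\nabla u|^2\Big). \]
\end{enumerate}
The space is called \emph{non-collapsed} if $\mm=\HH^N$.
\end{Definition}

If $N<\infty$, then $X$ is proper and the Bishop--Gromov inequality holds. In the non-collapsed case we have $\Theta\leq1$ everywhere (see \cite{DPG}).

\begin{Definition}[locally RCD space]
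A separable, locally compact, possibly incomplete length space $(\RR,d)$ with a Radon measure $\mm$ is called \emph{locally $\RCD(K,N)$} if every point has an open neighborhood that admits a measure preserving isometry onto an open subset of a locally compact $\RCD(K,N)$ space.
\end{Definition}

By considering small, closed, convex balls, we see that a connected Riemannian $n$-manifold with $\Ric\geq K$ is locally $\RCD(K,n)$. Similarly, a manifold with $\Ric+\nabla^2f\geq K$ and $\mm=e^{-f}dg$ is locally $\RCD(K,\infty)$.

\begin{Definition}[$\qq$-completeness] \label{Def:qcomplete}
We call $\RR$ \emph{$\qq$-complete} if there are compactly supported Lipschitz functions $\eta_i:\RR\to[0,1]$ such that:
\begin{enumerate}[label=(\arabic*)]
\item Every compact subset of $\RR$ lies in $\{\eta_i=1\}$ for large $i$.
\item $|\nabla\eta_i|\leq\delta_i+\rho_i$, where $\delta_i\to0$ are constants and $\rho_i\to0$ in $L^2(\RR)$ and in $L^{\qq}(\RR)$.
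\end{enumerate}
\end{Definition}

\subsection{Conventions}
We omit the measure in integrals, and pointwise relations between Sobolev functions are meant almost everywhere. By $\Lip_c$ we denote the compactly supported Lipschitz functions. Minimal weak upper gradients are local (see \cite{AGS14}). So for an open subset $V$ of a locally RCD space, the space $W^{1,2}_{\loc}(V)$ and the pairing $\langle\nabla u,\nabla w\rangle$ are well defined. We let $W^{1,2}(V)$ be the Hilbert space of all $u\in W^{1,2}_{\loc}(V)$ with $u,|\nabla u|\in L^2(V)$. Differential equations are understood weakly, with test functions in $\Lip_c(V)$, and $D_{\loc}(V)$ consists of all $u\in W^{1,2}_{\loc}(V)$ with $\triangle u\in L^2_{\loc}(V)$.

\section{Calculus on incomplete spaces} \label{sec:calculus}
In this section we localize the second order calculus of RCD spaces. On a smooth manifold, both lemmas of this section are classical. We will need the following known properties of an $\RCD(K,N)$ space $X$.

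\begin{enumerate}[label=(F\arabic*)]
\item The heat semigroup $P_t$ is Markovian and $|\nabla P_tu|\leq e^{-Kt}P_t|\nabla u|$ for $u\in W^{1,2}$ (see \cite{Sav}).
\item Lipschitz functions are dense in $W^{1,2}$. If $X$ is locally compact, $V$ is open and $Q\subset V$ is compact, then there is an $\eta\in\Lip_c(V)\cap D(\triangle)$ with $0\leq\eta\leq1$, $\eta\equiv1$ near $Q$ and $\triangle\eta\in L^\infty$ (see \cite{AGS14,AMS}).
\item Every $u\in D(\triangle)$ has a symmetric Hessian, which depends linearly on $u$ and satisfies $\int|\nabla^2u|^2\leq\int((\triangle u)^2-K|\nabla u|^2)$. Call $u$ \emph{regular} if $u,|\nabla u|\in L^\infty$ and $\triangle u\in W^{1,2}$. Regular functions are dense in $D(\triangle)$ in the graph norm. If $u$ is regular, then $|\nabla u|^2\in W^{1,2}$, $\nabla|\nabla u|^2=2\nabla^2u(\nabla u)$ and
\begin{equation} \label{eq:Gigli}
-\frac12\int\langle\nabla\xi,\nabla|\nabla u|^2\rangle\geq\int\xi\big(|\nabla^2u|^2+\langle\nabla u,\nabla\triangle u\rangle+K|\nabla u|^2\big)
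\end{equation}
for all non-negative $\xi\in W^{1,2}\cap L^\infty$. The same holds with $(\triangle u)^2/N$ in place of $|\nabla^2u|^2$ (see \cite[section 3.3]{Gig18} and \cite{Sav,EKS}).
\end{enumerate}

We also note that on a locally RCD space, any $u\in W^{1,2}_{\loc}$ with $|\nabla u|\leq1$ has a $1$-Lipschitz representative. To see this, we may assume that $u$ is bounded. Multiplying by a cutoff function and using Definition \ref{Def:RCD}(3) shows that $u$ is continuous. The same property, applied to $\max\{-\rho,\min\{u-u(x),\rho\}\}$ for $\rho=(r-d(x,\cdot))_+$ and small $r$, shows that $u$ is $1$-Lipschitz near any point $x$. On a length space this suffices.

For the rest of this section let $V$ be an open subset of a locally $\RCD(K,N)$ space.

\begin{Lemma}[Bochner inequality] \label{Lem:Bochner}
If $u\in D_{\loc}(V)$, then $v:=|\nabla u|\in W^{1,2}_{\loc}(V)$. Set $\sigma:=\langle\nabla v,\nabla u\rangle/v$ on $\{v>0\}$ and $\sigma:=0$ elsewhere. Let $\psi(s)=\Psi(s^2)$, where $\Psi\geq0$ is $C^1$ on $[0,\infty)$ and $\Psi(t)$, $(1+t)\Psi'(t)$ are bounded. Then for all non-negative $\varphi\in\Lip_c(V)$
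\begin{multline} \label{eq:Bochner}
\int\varphi\psi(v)\big(2|\nabla v|^2-\sigma^2+Kv^2\big)\\
\leq\int\varphi\psi(v)(\triangle u)^2+\int\big\langle\nabla(\varphi\psi(v)),\triangle u\nabla u-v\nabla v\big\rangle
\end{multline}
and
\begin{equation} \label{eq:BochnerN}
\int\varphi\Big(\frac{(\triangle u)^2}N+Kv^2\Big)\leq\int\varphi(\triangle u)^2+\int\langle\nabla\varphi,\triangle u\nabla u-v\nabla v\rangle.
\end{equation}
\end{Lemma}

\begin{proof}
Both inequalities are linear in $\varphi$. So by a partition of unity and (F2) we may assume that $u\in D(\triangle)$ on an RCD space. Choose regular functions $u_k\to u$ in the graph norm. Then $\nabla u_k$, $\nabla^2u_k$ and $\triangle u_k$ converge in $L^2$. The functions $v_k:=|\nabla u_k|$ satisfy $|\nabla v_k|\leq|\nabla^2u_k|$ and hence converge to $v$ weakly in $W^{1,2}$. It follows that
\begin{equation} \label{eq:Kato}
v\nabla v=\nabla^2u(\nabla u),\qquad|\nabla v|\leq|\nabla^2u|.
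\end{equation}

Apply (\ref{eq:Gigli}) to $u_k$ and $\xi=\varphi\Psi(v_k^2)$ and integrate the term containing $\nabla\triangle u_k$ by parts. This gives (\ref{eq:Bochner}) for $u_k$, with the squared norm of the Hessian in place of $2|\nabla v|^2-\sigma^2$. By (\ref{eq:Kato}) and our assumption on $\Psi$, all integrands are continuous expressions of at most quadratic growth in $(\nabla u_k,\nabla^2u_k,\triangle u_k)$. So we can pass to the limit.

Finally, any symmetric tensor $H$ and unit vector $\nu$ satisfy $|H|^2\geq2|H\nu|^2-H(\nu,\nu)^2$. Since $\nabla v=0$ on $\{v=0\}$, this proves (\ref{eq:Bochner}). The same approximation gives (\ref{eq:BochnerN}).
\end{proof}

The next lemma replaces the method of difference quotients. See \cite{BV} for related results on the $p$-Laplacian.

\begin{Lemma}[interior regularity] \label{Lem:regularity}
Let $a:[0,\infty)\to(0,1]$ be smooth with $(sa(s))'\geq c>0$. Assume that $u\in W^{1,2}(V)$ and $h\in L^2(V)$ satisfy $\DIV(a(|\nabla u|)\nabla u)=h$. Then $u\in D_{\loc}(V)$ and for any compact $Q\subset V$
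\[ \|\triangle u\|_{L^2(Q)}+\big\|\nabla|\nabla u|\big\|_{L^2(Q)}\leq C(Q,V,c)\big(\|u\|_{W^{1,2}(V)}+\|h\|_{L^2(V)}\big). \]
\end{Lemma}

\begin{proof}
We may assume that $V$ lies in an $\RCD(K,N)$ space $X$ and that $K\leq0$. Choose $\eta$ as in (F2). After cutting off $u$, we have $u\in W^{1,2}(X)$ and the equation still holds near $\supp\eta$. Write $v:=|\nabla u|$ and $E:=\|u\|_{W^{1,2}}+\|h\|_{L^2}$. For small $t>0$ set
\begin{gather*}
J_t:=(1-t\triangle)^{-1}=\int_0^\infty e^{-s}P_{ts}\,ds,\\
u_t:=J_tu,\qquad w:=\frac{u-u_t}t=-\triangle u_t.
\end{gather*}
By (F1) we have $|\nabla u_t|\leq\kappa J_{\kappa t}v$, where $\kappa:=(1+Kt)^{-1}\leq1+Ct$.

The function $G(s):=\int_0^s(a(r)-c)r\,dr$ is convex and $0\leq G'(s)\leq s$. Using Jensen's inequality in the last step, we get
\begin{multline*}
t\,(a(v)-c)\langle\nabla u,\nabla w\rangle\geq G'(v)(v-|\nabla u_t|)\\
\geq G(v)-G(|\nabla u_t|)\geq G(v)-J_{\kappa t}\big(G(\kappa v)\big).
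\end{multline*}
Integrate this against $\eta^2$. The operator $J_{\kappa t}$ is symmetric, and we have $|J_{\kappa t}\eta^2-\eta^2|\leq\kappa t\|\triangle\eta^2\|_{L^\infty}$ and $G(\kappa v)-G(v)\leq Ctv^2$. Hence
\[ \int\eta^2(a(v)-c)\langle\nabla u,\nabla w\rangle\geq-CE^2. \]
On the other hand, since $u=u_t+tw$,
\[ \int\eta^2\langle\nabla u,\nabla w\rangle\geq\int\eta^2\langle\nabla u_t,\nabla w\rangle=\int\eta^2w^2-2\int\eta w\langle\nabla\eta,\nabla u_t\rangle. \]
So testing the equation with $\eta^2w$ yields
\[ c\|\eta w\|_{L^2}^2\leq CE^2+CE\|\eta w\|_{L^2}. \]
Thus $\|\eta\triangle u_t\|_{L^2}\leq CE$. As $u_t\to u$ in $W^{1,2}$, we obtain the bound on $\triangle u$ in a neighborhood of $Q$. The bound on $\nabla v$ follows by applying (F3) and (\ref{eq:Kato}) to the product of $u$ with a further cutoff function.
\end{proof}

\section{A Bochner inequality for quasilinear equations}
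In this section we derive the inequality on which our gradient estimate is based. It is a weighted form of Bochner's formula for the flux $a(|\nabla u|)\nabla u$. In Euclidean space, computations of this type are well known; compare with \cite{CMa}.

Let $0<\eps<1$. We call a function $a:[0,\infty)\to(0,1]$ \emph{$\eps$-admissible} if
\[ a(s)=\exp\Big(-\int_0^s\frac{b(r)}r\,dr\Big),\qquad b\in C^\infty_c((0,\infty)),\qquad0\leq b\leq1-\eps. \]
Then $a$ is non-increasing, $sa'=-ab$ and $(sa)'=a(1-b)\geq\eps\inf a>0$. So Lemma \ref{Lem:regularity} applies. By a \emph{weight} we mean a smooth, non-decreasing function $\gamma:[0,\infty)\to[0,\infty)$ that vanishes near $0$ and is constant near $\infty$.

\begin{Lemma} \label{Lem:flux}
Let $V$ be an open subset of a locally $\RCD(K,N)$ space, $a$ an $\eps$-admissible function and $\gamma$ a weight. Assume that $u,h\in W^{1,2}_{\loc}(V)$ satisfy $\DIV(a(v)\nabla u)=h$, where $v=|\nabla u|$. Set $T:=\nabla v-b(v)\sigma\nabla u/v$ on $\{v>0\}$ and $T:=0$ elsewhere. Then for all non-negative $\varphi\in\Lip_c(V)$
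\[ \int\varphi\gamma\big(a\langle\nabla u,\nabla h\rangle+Ka^2v^2+\eps a^2|T|^2\big)\leq-\int\gamma a^2v\langle\nabla\varphi,T\rangle. \]
Here $a$ and $\gamma$ are evaluated at $v$.
\end{Lemma}

\begin{proof}
By Lemma \ref{Lem:regularity} we have $u\in D_{\loc}(V)$, so the equation can be expanded. It gives
\[ \triangle u=b\sigma+\frac ha,\qquad\triangle u\nabla u-v\nabla v=\frac ha\nabla u-vT. \]
Set $\tau^2:=|\nabla v|^2-\sigma^2$. Then
\[ |T|^2=(1-b)^2\sigma^2+\tau^2,\qquad\langle\nabla v,T\rangle=(1-b)\sigma^2+\tau^2. \]
We apply (\ref{eq:Bochner}) with $\psi=\gamma a^2$, for which $v\psi'=a^2(v\gamma'-2b\gamma)$. The terms on the right-hand side that contain $h$ add up to
\begin{multline*}
\int\Big(\varphi\gamma(h^2+2ab\sigma h)+\varphi a(v\gamma'-2b\gamma)\sigma h+\gamma ah\langle\nabla\varphi,\nabla u\rangle\Big)\\
=\int h\Big(\varphi\gamma h+a\langle\nabla(\varphi\gamma),\nabla u\rangle\Big)=-\int\varphi\gamma a\langle\nabla u,\nabla h\rangle.
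\end{multline*}
For the last equality, test the equation with the product of $\varphi\gamma$ and a truncation of $h$. The truncation can be removed since $v\gamma'(v)$ is bounded.

The other terms on the right-hand side are $-\int\gamma a^2v\langle\nabla\varphi,T\rangle$ and
\begin{multline*}
\int\varphi a^2\Big(\gamma b^2\sigma^2-(v\gamma'-2b\gamma)\big((1-b)\sigma^2+\tau^2\big)\Big)\\
\leq\int\varphi\gamma a^2\big((2b-b^2)\sigma^2+2b\tau^2\big),
\end{multline*}
where we have used $\gamma'\geq0$. The left-hand side of (\ref{eq:Bochner}) equals $\int\varphi\gamma a^2(\sigma^2+2\tau^2+Kv^2)$. So the lemma follows from
\[ (1-b)^2\sigma^2+2(1-b)\tau^2\geq\eps|T|^2. \qedhere \]
\end{proof}

\section{Gradient estimate on a covering} \label{sec:gradient}
In this and the next section we work in the setting of Theorem \ref{Thm:cover}. The space $\td\RR$ is connected, locally compact and metric, and hence $\sigma$-compact. So the fibers of $\pi$ are at most countable and $\td\RR$ is locally $\RCD(K,N)$. As in \cite{FGSW}, we will measure functions on $\td\RR$ by summing over the sheets:
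\[ \|w\|_\pi(x):=\Big(\sum_{y\in\pi^{-1}(x)}|w|^2(y)\Big)^{1/2},\qquad x\in\RR. \]
Note that $\int_{\td\RR}w^2=\int_\RR\|w\|_\pi^2$. Fix a locally finite cover of $\RR$ by connected, relatively compact, evenly covered open subsets. We call these subsets \emph{charts}.

\begin{Proposition}[gradient estimate] \label{Prop:gradient}
For any $f\in\Lip_c(\td\RR)$ and $\Lambda\geq|K|+2$ there is a function $u\in W^{1,2}(\td\RR)$ such that
\[ \Lambda u-\triangle u=f\qquad\text{and}\qquad\|\nabla u\|_\pi\in L^\infty(\RR). \]
\end{Proposition}

\begin{proof}
We first construct the bundle of signs. For $x\in\RR$ equip $\Omega_x:=\{\pm1\}^{\pi^{-1}(x)}$ with the product of the uniform probability measures, and set
\[ \ZZ:=\{(x,\omega)\;:\;x\in\RR,\ \omega\in\Omega_x\}. \]
Over a chart $V$ we can identify $\ZZ$ with $V\times\Omega_V$, where $\Omega_V$ is the probability space of all assignments of signs to the sheets over $V$. Over each component of an intersection of two charts, the two identifications differ by a fixed bijection between the sets of sheets. Therefore the product measures on the sets $V\times\Omega_V$ define a measure on $\ZZ$, and the gradient in $x$, for fixed $\omega$, does not depend on the chart. We view functions on $\RR$ as functions on $\ZZ$. As the fibers have mass one, this preserves all $L^p$-norms.

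Let $\mathcal W$ be the Hilbert space of functions $U$ on $\ZZ$ that belong to $L^2(\Omega_V;W^{1,2}(V))$ for each chart and satisfy $\int_\ZZ(U^2+|\nabla U|^2)<\infty$. Set
\[ F(x,\omega):=\sum_{y\in\pi^{-1}(x)}\omega(y)f(y). \]
The number of points of $\supp f$ in a fiber is uniformly bounded. So $F\in\mathcal W$ and $|\nabla F|\leq L$ for some $0<L<\infty$. Write $E:=\int_\ZZ F^2$.

Next, we choose the nonlinearities. Fix
\[ \eps:=\frac{\qq-2}{\qq+2},\qquad\text{so that}\qquad1+\frac1\eps=\frac{2\qq}{\qq-2}. \]
For $j\geq4$ let $a_j$ be the $\eps$-admissible function given by some $b_j\in C_c^\infty((2L,\infty))$ with $b_j\equiv1-\eps$ on $[3L,jL]$. Then $a_j\equiv1$ on $[0,2L]$ and
\begin{equation} \label{eq:aj}
a_j(s)\leq\Big(\frac{3L}{\min\{s,jL\}}\Big)^{1-\eps}\qquad\text{for all}\qquad s>0.
\end{equation}
With $A_j(s):=\int_0^sa_j(r)r\,dr$, the functional
\[ U\longmapsto\int_\ZZ\Big(A_j(|\nabla U|)+\frac\Lambda2U^2-FU\Big) \]
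is convex, continuous and coercive on $\mathcal W$. Let $U_j$ be its minimizer, set $v_j:=|\nabla U_j|$ and abbreviate $a_j=a_j(v_j)$. Varying in the direction $U_j$ and using $\Lambda\geq2$ gives
\begin{equation} \label{eq:energy}
\int_\ZZ\big(a_jv_j^2+U_j^2\big)\leq E.
\end{equation}
We can also vary in the directions $\varphi(x)\beta(\omega)$, where $V$ is a chart, $\varphi\in\Lip_c(V)$ and $\beta\in L^\infty(\Omega_V)$. Since $W^{1,2}(V)$ is separable, it follows that for almost every $\omega\in\Omega_V$
\begin{equation} \label{eq:EL}
\DIV(a_j\nabla U_j)=\Lambda U_j-F=:h_j\qquad\text{on}\qquad V\times\{\omega\}.
\end{equation}

\begin{Claim1}
For any weight $\gamma$ that vanishes on $[0,L]$ and any $\eta\in\Lip_c(\RR)$
\[ \int_\ZZ\eta^2\gamma(v_j)a_jv_j^2\leq\frac1\eps\int_\ZZ|\nabla\eta|^2\gamma(v_j)a_j^2v_j^2. \]
\end{Claim1}

\begin{proof}
Wherever $v_j\geq L$, we have
\[ a_j\langle\nabla U_j,\nabla h_j\rangle+Ka_j^2v_j^2\geq a_jv_j\big((\Lambda-|K|)v_j-L\big)\geq a_jv_j^2. \]
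Let $\varphi\in\Lip_c(V)$ be non-negative, apply Lemma \ref{Lem:flux} to (\ref{eq:EL}) and integrate over $\omega$. We obtain
\begin{equation} \label{eq:averaged}
\int_\ZZ\varphi\gamma(v_j)\big(a_jv_j^2+\eps a_j^2|T_j|^2\big)\leq-\int_\ZZ\gamma(v_j)a_j^2v_j\langle\nabla\varphi,T_j\rangle.
\end{equation}
To justify the integration, let $V'\Subset V$ be open. The map $\omega\mapsto v_j(\cdot,\omega)$ is measurable into $L^2(V')$ and takes values in the separable Hilbert space $W^{1,2}(V')$. So it is measurable into the latter space, and it is square integrable by Lemma \ref{Lem:regularity}.

Inequality (\ref{eq:averaged}) is linear in $\varphi$ and its integrands do not depend on the chart. So by a partition of unity it holds for $\varphi=\eta^2$. The claim now follows from
\[ 2v_j|\eta||\nabla\eta||T_j|\leq\eps\eta^2|T_j|^2+\eps^{-1}v_j^2|\nabla\eta|^2. \qedhere \]
\end{proof}

\begin{Claim2}
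For any chart $V$
\[ \lim_{j\to\infty}\int_{(V\times\Omega_V)\cap\{v_j>2L\}}v_j=0. \]
\end{Claim2}

\begin{proof}
Fix a weight $\gamma_0$ with $\gamma_0\equiv0$ on $[0,L]$ and $\gamma_0\equiv1$ on $[2L,\infty)$. Consider the functions $\eta_i$ from Definition \ref{Def:qcomplete}, where $i$ is so large that $\eta_i\equiv1$ on $V$. Set $z_j:=a_jv_j$. Since $sa_j(s)$ is increasing, we have $z_j\geq2L$ on $\{v_j>2L\}$. So Claim 1 gives
\begin{equation} \label{eq:excess}
2L\eps\int_{(V\times\Omega_V)\cap\{v_j>2L\}}v_j\leq\int_\ZZ z_j^2|\nabla\eta_i|^2.
\end{equation}
We have $z_j^2\leq a_jv_j^2$ everywhere. By (\ref{eq:aj}) we also have
\begin{align*}
z_j^{1+1/\eps}&\leq(3L)^{(1-\eps)/\eps}a_jv_j^2&&\text{on}\quad\{v_j\leq jL\},\\
z_j^2&\leq(3/j)^{1-\eps}a_jv_j^2&&\text{on}\quad\{v_j>jL\}.
\end{align*}
So by (\ref{eq:energy}), H\"older's inequality and the choice of $\eps$,
\[ \int_\ZZ z_j^2|\nabla\eta_i|^2\leq2E\delta_i^2+C\|\rho_i\|_{L^{\qq}(\RR)}^2+(3/j)^{1-\eps}E\|\nabla\eta_i\|_{L^\infty}^2, \]
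where $C$ is independent of $i$ and $j$. The left-hand side of (\ref{eq:excess}) does not depend on $i$. So the claim follows by letting first $j\to\infty$ and then $i\to\infty$.
\end{proof}

We now pass to the limit. The function $s\mapsto\gamma_0(s)/a_j(s)$ is also a weight. For this weight, Claim 1 and (\ref{eq:energy}) give
\[ \int_\ZZ\eta^2\gamma_0(v_j)v_j^2\leq\eps^{-1}E\|\nabla\eta\|^2_{L^\infty}. \]
So $U_j$ is bounded in $L^2(\Omega_V;W^{1,2}(V))$ for each chart. A subsequence converges weakly in all these spaces to a function $U$. By Claim 2, $\nabla U$ is also the weak limit of the vector fields $1_{\{v_j\leq2L\}}\nabla U_j$. Together with (\ref{eq:energy}) this implies that
\[ U\in\mathcal W\qquad\text{and}\qquad|\nabla U|\leq2L. \]
Claim 2 also shows that $(1-a_j)\nabla U_j\to0$ in $L^1(V\times\Omega_V)$. Hence for all $\varphi\in\Lip_c(V)$ and $\beta\in L^\infty(\Omega_V)$
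\begin{equation} \label{eq:linear}
\int_{V\times\Omega_V}\beta\big(\langle\nabla U,\nabla\varphi\rangle+(\Lambda U-F)\varphi\big)=0.
\end{equation}

Finally, define
\[ u(y):=\int_{\Omega_{\pi(y)}}\omega(y)\,U(\pi(y),\omega)\,d\omega,\qquad y\in\td\RR. \]
On each sheet over a chart $V$, this is an integral with values in $W^{1,2}(V)$. The functions $\omega\mapsto\omega(y)$, for $y\in\pi^{-1}(x)$, are orthonormal in $L^2(\Omega_x)$. So the same integral with $F$ in place of $U$ equals $f(y)$. Choosing $\beta$ in (\ref{eq:linear}) to be the sign of a sheet, we find that $\Lambda u-\triangle u=f$ on this sheet. Moreover, by Bessel's inequality,
\[ \|u\|_\pi^2(x)\leq\int_{\Omega_x}U^2d\omega,\qquad\|\nabla u\|_\pi^2(x)\leq\int_{\Omega_x}|\nabla U|^2d\omega\leq4L^2. \]
So $\|\nabla u\|_\pi$ is bounded, and integration over $\RR$ shows that $u\in W^{1,2}(\td\RR)$.
\end{proof}

\section{The completed covering and proof of Theorem \ref{Thm:cover}}
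In this section we verify the conditions of Definition \ref{Def:RCD}. Balls in $\td\RR$ will only be known to have finite measure after Lemma \ref{Lem:volume}. We begin by lifting the cutoff functions.

\begin{Lemma} \label{Lem:density}
\begin{enumerate}[label=(\alph*)]
\item If $w\in L^2(\td\RR)$ and $\|w\|_\pi$ is bounded, then there are $\chi_i\in\Lip_c(\td\RR)$, $0\leq\chi_i\leq1$, such that $\int w^2|\nabla\chi_i|^2\to0$ and such that every compact set lies in $\{\chi_i=1\}$ for large $i$.
\item $\Lip_c(\td\RR)$ is dense in $W^{1,2}(\td\RR)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
For (a), observe that
\[ \int_{\td\RR}w^2|\nabla(\eta_i\circ\pi)|^2\leq2\delta_i^2\int_{\td\RR}w^2+2\sup\|w\|_\pi^2\int_\RR\rho_i^2\longrightarrow0. \]
Fix $i$ and write $\eta_i$ as a finite sum of non-negative Lipschitz functions, each with compact support in a chart. Enumerate the sheets over each chart, lift each summand to the first $l$ sheets and let $\chi_{i,l}$ be the sum of these lifts. Then $|\nabla\chi_{i,l}|$ is bounded independently of $l$, and on any compact set $\chi_{i,l}=\eta_i\circ\pi$ for large $l$. By dominated convergence, we can take $\chi_i:=\chi_{i,l_i}$ for sufficiently large $l_i$.

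For (b), let $u\in W^{1,2}(\td\RR)$. Then $\|u\|_\pi\in W^{1,2}(\RR)$ and $|\nabla\|u\|_\pi|\leq\|\nabla u\|_\pi$, as one sees by summing over finitely many sheets first. Set
\[ u_k:=u\cdot\big(\min\{1,k/\|u\|_\pi\}\circ\pi\big). \]
Then $\|u_k\|_\pi\leq k$, $\|\nabla u_k\|_\pi\leq2\|\nabla u\|_\pi$ and $u_k=u$ over $\{\|u\|_\pi\leq k\}$. So $u_k\to u$ in $W^{1,2}$. By (a), each $u_k$ is a limit of compactly supported Sobolev functions. These can be approximated using a partition of unity and (F2).
\end{proof}

Consider the Dirichlet form $\int|\nabla u|^2$ with domain $W^{1,2}(\td\RR)$. Denote its generator by $\triangle$, its sub-Markovian semigroup by $P_t$ and its resolvent by $R_\Lambda=(\Lambda-\triangle)^{-1}$. By Lemma \ref{Lem:density}(b), the function $u$ in Proposition \ref{Prop:gradient} is equal to $R_\Lambda f$.

\begin{Lemma} \label{Lem:BE}
Property (4) of Definition \ref{Def:RCD} holds for this Dirichlet form. Moreover,
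\begin{equation} \label{eq:BE}
|\nabla P_tf|\leq e^{-Kt}P_t|\nabla f|\qquad\text{for all}\qquad f\in W^{1,2}(\td\RR).
\end{equation}
\end{Lemma}

\begin{proof}
Let first $f\in\Lip_c(\td\RR)$, $\Lambda\geq|K|+2$, $u:=R_\Lambda f$ and $v:=|\nabla u|$. Then $\triangle u=\Lambda u-f\in W^{1,2}\cap L^\infty$. By Proposition \ref{Prop:gradient}, we have $v\in L^\infty$ and we can apply Lemma \ref{Lem:density}(a) to $w=v$. Inequality (\ref{eq:Bochner}) for $\psi\equiv1$ and $\varphi=\chi_i^2$, combined with $\sigma^2\leq|\nabla v|^2$ and Young's inequality, gives
\[ \int\chi_i^2|\nabla v|^2\leq C\int\big((\triangle u)^2+v^2+v^2|\nabla\chi_i|^2\big). \]
So $v$ and $v^2$ belong to $W^{1,2}(\td\RR)$.

After an integration by parts, (\ref{eq:BochnerN}) becomes
\[ -\frac12\int\langle\nabla\varphi,\nabla v^2\rangle\geq\int\varphi\Big(\frac{(\triangle u)^2}N+\langle\nabla u,\nabla\triangle u\rangle+Kv^2\Big). \]
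The term in parentheses is in $L^2$. So by Lemma \ref{Lem:density}(b) the inequality holds for all non-negative $\varphi\in W^{1,2}(\td\RR)$. This proves property (4) for our $u$. For a general $u\in D(\triangle)$ with $\triangle u\in W^{1,2}$, choose $f_k\in\Lip_c(\td\RR)$ converging to $\Lambda u-\triangle u$ in $W^{1,2}$. Then $R_\Lambda f_k\to u$ and $\triangle R_\Lambda f_k\to\triangle u$ in $W^{1,2}$, and property (4) passes to the limit.

Return to $u=R_\Lambda f$ and apply (\ref{eq:Bochner}) with $\psi(s)=(s^2+\delta^2)^{-1/2}$. Integrating by parts as before and using $-s\psi'\leq\psi$, we obtain
\[ \int\psi(v)v\langle\nabla\varphi,\nabla v\rangle+(\Lambda+K)\int\varphi\psi(v)v^2\leq\int\varphi\psi(v)\langle\nabla u,\nabla f\rangle. \]
Letting $\delta\to0$ yields
\[ \int\langle\nabla\varphi,\nabla v\rangle+(\Lambda+K)\int\varphi v\leq\int\varphi|\nabla f|. \]
By density we can take $\varphi=(v-R_{\Lambda+K}|\nabla f|)_+$. This shows that
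\[ |\nabla R_\Lambda f|\leq R_{\Lambda+K}|\nabla f|. \]
This bound extends to all $f\in W^{1,2}(\td\RR)$. Iterating it $k$ times with $\Lambda=k/t$, for large $k$, gives
\[ |\nabla(\Lambda R_\Lambda)^kf|\leq(\Lambda R_{\Lambda+K})^k|\nabla f|. \]
By the spectral theorem, both sides converge in $L^2$ to the corresponding sides of (\ref{eq:BE}) as $k\to\infty$.
\end{proof}

Next, we bound the volume growth. We use the semigroup proof of Hamilton's gradient estimate (cf.\ \cite{Ham,BGL}) to show that a certain $L^2$-function cannot decay too quickly.

\begin{Lemma} \label{Lem:volume}
There are $p\in\td\RR$ and $C<\infty$ such that $B(p,r)\subset\td\RR$ has measure at most $Ce^{Cr^2}$ for all $r>0$.
\end{Lemma}

\begin{proof}
Choose a non-zero $f\in\Lip_c(\td\RR)$ with $0\leq f\leq\frac12$ and set $u:=P_1f$. Then $0\leq u\leq\frac12$, and $u\not\equiv0$ because $P_1$ is injective. For small $\delta>0$ the convex function
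\[ \Phi(s):=(s+\delta)\log(s+\delta)-\delta\log\delta \]
vanishes at $0$ and is non-positive on $[0,\frac12]$. Differentiating $\int(P_s\varphi)\Phi(P_{1-s}f)$ in $s$, for $\varphi\in L^2\cap L^\infty$, shows that
\[ P_1\Phi(f)-\Phi(u)=\int_0^1P_s\Big(\frac{|\nabla P_{1-s}f|^2}{P_{1-s}f+\delta}\Big)ds. \]
By the Cauchy--Schwarz inequality, the bound $P_s1\leq1$ and (\ref{eq:BE}), the integrand is at least
\[ \frac{(P_s|\nabla P_{1-s}f|)^2}{u+\delta}\geq e^{-2|K|}\frac{|\nabla u|^2}{u+\delta}. \]
The left-hand side of the identity is at most $-(u+\delta)\log(u+\delta)$. It follows that $\sqrt{-\log(u+\delta)}$ is $e^{|K|}$-Lipschitz. In particular, $u$ is continuous. Choose $p$ with $u(p)>0$ and let $\delta\to0$. We obtain $u\geq C^{-1}e^{-Cd^2(p,\cdot)}$. Since $u\in L^2$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:cover}]
The subset $\td\RR\subset\td X$ is locally compact and dense, and hence open. The extended measure has full support and satisfies property (1) of Definition \ref{Def:RCD} by Lemma \ref{Lem:volume}. By locality, restriction is an isometric embedding $W^{1,2}(\td X)\to W^{1,2}(\td\RR)$. Its image contains $\Lip_c(\td\RR)$, so it is surjective by Lemma \ref{Lem:density}(b). This proves property (2). Property (3) follows from the observation at the beginning of section \ref{sec:calculus}, and property (4) from Lemma \ref{Lem:BE}.
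\end{proof}

\section{Codimension greater than two and proof of Theorem \ref{Thm:global}}
We now check that Theorem \ref{Thm:cover} applies to the spaces from the introduction.

\begin{Lemma} \label{Lem:codim}
\begin{enumerate}[label=(\alph*)]
\item A connected Riemannian manifold $\RR$ whose completion $X=\RR\sqcup S$ is locally compact and satisfies (\ref{eq:tube}) is $\qq$-complete for all $2<\qq<\pp$.
\item Let $X$ be a non-collapsed $\RCD(K,n)$ space and $S\subset X$ a closed subset with $\dim_{\HH}S<n-2$. Then $d$ restricts to a length metric on $\RR:=X\setminus S$, and $\RR$ is $\qq$-complete for some $\qq>2$.
\end{enumerate}
\end{Lemma}

\begin{proof}
In both cases $X$ is proper. Fix $p\in X$ and set $H(t):=\min\{1,t_+\}$ and $\zeta_i:=H(2-d(p,\cdot)/i)$. If $S=\emptyset$, we can take $\eta_i=\zeta_i$. Otherwise, in case (a) we set
\[ \eta_i:=\min\{\zeta_i,H(d(\cdot,S)/s_i-1)\}. \]
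Then $|\nabla\eta_i|\leq1/i+\rho_i$, where $\rho_i$ is $s_i^{-1}$ times the characteristic function of $\{d(\cdot,S)<3s_i\}\cap B(p,3i)$. By (\ref{eq:tube}), $\rho_i\to0$ in $L^2\cap L^{\qq}$ if $s_i\to0$ fast enough.

In case (b) choose $\qq>2$ with $\dim_{\HH}S<n-\qq$. Cover $S\cap\overline{B(p,2i)}$ by finitely many balls $B(x_k,r_k)$ with $x_k\in S$, $r_k<1/i$ and $\sum_kr_k^{n-\qq}<1/i$. Let $\eta_i$ be the minimum of $\zeta_i$ and the functions $H(d(x_k,\cdot)/r_k-1)$. Then we can take $\rho_i:=\max_kr_k^{-1}1_{B(x_k,3r_k)}$, and Bishop's inequality gives $\int(\rho_i^2+\rho_i^{\qq})\leq C/i$.

It remains to compare $d$ with the induced length metric $d_\RR\geq d$, which could a priori be infinite. For $x\in\RR$ and $D<\infty$, the function $w:=(D-d_\RR(x,\cdot))_+$ is bounded, has bounded support and is locally $1$-Lipschitz on $\RR$. Since $\HH^n(S)=0$, the functions $\eta_iw$ converge to $w$ in $W^{1,2}(X)$, and $|\nabla w|\leq1$. So $w$ is $1$-Lipschitz with respect to $d$. Letting $D\to\infty$ shows that $d_\RR=d$.
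\end{proof}

By a theorem of Wang \cite{Wan}, for every point $x$ of an $\RCD(K,n)$ space and every $r>0$ there is an $r'>0$ such that all loops in $B(x,r')$ are contractible in $B(x,r)$. So every connected open subset has a simply connected covering.

\begin{proof}[Proof of Theorem \ref{Thm:global}]
Let $\td X$ be the completion of the universal cover of $\RR=X\setminus S$. It is an $\RCD(K,n)$ space by Lemma \ref{Lem:codim}(b) and Theorem \ref{Thm:cover}. Its measure agrees with $\HH^n$ on $\td\RR$. By the Bishop--Gromov inequality, small $r$-balls have measure at least $cr^n$, locally uniformly. So the null set $\td X\setminus\td\RR$ is also $\HH^n$-null and $\td X$ is non-collapsed.

The group $\Gamma$ acts isometrically on the proper space $\td X$. Points of $\td\RR$ have trivial stabilizers and uniformly separated orbits, so the action is proper. The isometry $\td\RR/\Gamma=\RR$ extends to an isometry $\td X/\Gamma=X$.

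In case (a), Bishop's inequality gives
\[ |\Gamma|\,\HH^n(X)=\HH^n(\td X)\leq\HH^n(S^n). \]
A non-collapsed $\RCD(n-1,n)$ space with the volume of $S^n$ is isometric to $S^n$ (see \cite{HM}), which settles the case of equality.

In case (b) we follow Cheeger and Gromoll (cf.\ \cite{MW}). By Gigli's splitting theorem \cite{Gig13}, $\td X=\IR^k\times Y$, where $Y$ contains no line. Isometries respect this splitting. Since $\Gamma$ acts cocompactly, $Y$ is compact. So the action of $\Gamma$ on $\IR^k$ has finite kernel and crystallographic image. By Bieberbach's theorem, a finite index subgroup of $\Gamma$ surjects onto $\IZ^k$ with finite kernel. Such a group contains $\IZ^k$ with finite index.
\end{proof}

\section{Local fundamental groups}
In order to apply Theorem \ref{Thm:cover} to a ball, we move its boundary to infinity by a time change. We use the following theorem of Han and Sturm \cite{HS}. Let $(X,d,\mm)$ be an $\RCD(K,n)$ space, $n\geq2$, and let $w$ be a Lipschitz function with bounded Laplacian that is constant outside a compact set. Then $X$, equipped with the length element $e^wds$ and the measure $e^{2w}\mm$, is an $\RCD(K',N')$ space whenever $N'>n$ and
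\begin{equation} \label{eq:HS}
K'\leq e^{-2w}\Big(K-\frac{(n-2)(N'-2)}{N'-n}|\nabla w|^2-\triangle w\Big).
\end{equation}
The increase in the dimension will be harmless, because we can let $N'$ depend on the scale.

\begin{proof}[Proof of Theorem \ref{Thm:local}]
By rescaling we may assume that $r=1$. In this proof, $C$ only depends on $n$. Set $\RR:=X\setminus S$. By Lemma \ref{Lem:codim}(b), any two points of $B(x,s)\cap\RR$ can be joined within this set by a curve of length less than $2s$: connect both to a point of $\RR$ that is very close to $x$. In particular, these sets are connected.

By \cite[Lemma 3.1]{MN} there is a Lipschitz function $\phi:X\to[0,1]$ with support in $B(x,1)$ such that $\phi\equiv1$ on $B(x,\frac14)$ and $|\nabla\phi|,|\triangle\phi|\leq C$. Let $\RR'$ be the component of $\{\phi>0\}\cap\RR$ that contains $B(x,\frac14)\cap\RR$. Equip it with the length element $\phi^{-1}ds$ and the measure $\phi^{-2}\HH^n$.

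\begin{Claim1}
$\RR'$ is $\qq$-complete for some $\qq>2$, and it is locally $\RCD(-C/\beta,n+\beta)$ for all $0<\beta\leq1$.
\end{Claim1}

\begin{proof}
The time change multiplies norms of gradients by $\phi$. Take $\eta_i$, $\delta_i$, $\rho_i$ for $\RR$ from Lemma \ref{Lem:codim}(b) and let $H$ be as in its proof. The functions $\eta_i\cdot H(2+i^{-1}\log\phi)$ have compact support in $\RR'$, and their new gradients are bounded by $\delta_i+C/i+\phi\rho_i$. Since $(\phi\rho_i)^q\phi^{-2}\leq\rho_i^q$ for all $q\geq2$, this proves the first assertion.

Fix a smooth, non-decreasing function $\chi$ with $\chi\equiv1$ near $0$ and $\chi(s)=s$ for $s\geq2$. For $0<\delta<\frac12$ set $\phi_\delta:=\delta\chi(\phi/\delta)$. Then
\[ \delta\leq\phi_\delta\leq1,\qquad|\nabla\phi_\delta|\leq C,\qquad\phi_\delta|\triangle\phi_\delta|\leq C. \]
So for $w=-\log\phi_\delta$ and $N'=n+\beta$, the right-hand side of (\ref{eq:HS}) is at least $-C/\beta$, independently of $\delta$. Near any given point of $\RR'$ we have $\phi_\delta=\phi$ for small $\delta$. This proves the second assertion.
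\end{proof}

Let $\td\RR'$ be the universal cover of $\RR'$ and $\td\mm$ its measure.

\begin{Claim2}
If $z\in\td\RR'$ lies over $B(x,\frac14)$ and $0<s\leq1$, then
\[ \td\mm(B(z,s))\leq e^{Cs}\omega_ns^n. \]
\end{Claim2}

\begin{proof}
By the Bishop--Gromov inequality, in an $\RCD(K',N')$ space the measure of $B(z,2s)$ is at most $2^{N'}e^{|K'|s^2/2}$ times that of $B(z,s)$. By Theorem \ref{Thm:cover} and Claim 1 with $\beta=s$, we therefore have
\[ \td\mm(B(z,2s))\leq2^ne^{Cs}\,\td\mm(B(z,s))\qquad\text{for all}\qquad0<s\leq1. \]
Multiply these bounds over the scales $s/2,s/4,\ldots$. A neighborhood of $z$ is isometric to an open subset of $X$ and carries the measure $\HH^n$. So the density at $z$ is at most $1$, and the claim follows.
\end{proof}

We conclude with a counting argument of Anderson (cf.\ \cite{And}). Let $l:=\lfloor1/\theta\rfloor+1$, $B:=B(x,\eps)\cap\RR$ and $x'\in B$. Since $\RR'\subset B(x,1)\cap\RR$, it suffices to show that the image of $\pi_1(B,x')$ in $\pi_1(\RR',x')$ has fewer than $l$ elements.

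Assume not. Then a component $W\subset\td\RR'$ of the preimage of $B$ contains at least $l$ lifts of $x'$. The $2\eps$-balls around the lifts of $x'$ in $W$ cover the connected set $W$. So any two of these lifts can be joined by a chain of lifts with steps shorter than $4\eps$. Hence there are distinct lifts $z_1,\ldots,z_l$ within distance $4l\eps$ of $z_1$.

Set $s:=\sqrt\eps$. Each point of $B(x,s)\cap\RR$ can be reached from $x'$ by a curve in $\RR$ of length less than $s+\eps$. For small $\eps$ this curve lies in $B(x,\frac14)$. Its lifts starting at $z_1,\ldots,z_l$ have distinct endpoints in $B(z_1,s+5l\eps)$. So by volume comparison on $X$ and Claim 2,
\[ l\theta\omega_ns^n\leq l\,\HH^n(B(x,s))\leq\td\mm(B(z_1,s+5l\eps))\leq e^{C(s+5l\eps)}\omega_n(s+5l\eps)^n. \]
As $l\theta>1$, this is impossible if $\eps$ is small enough, depending on $n$ and $\theta$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor:Einstein}]
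The limit $X$ is a non-collapsed $\RCD(-(n-1),n)$ space. Its singular set is closed and has Hausdorff dimension at most $n-4$ by \cite{CC,CN}. Choose $\theta<\Theta(x)$ such that $k:=\lfloor1/\theta\rfloor=\lfloor1/\Theta(x)\rfloor$. Theorem \ref{Thm:local} applies for all small $r$. So the image of $\pi_1^{\loc}(\RR,x)$ in $\pi_1(B(x,r)\cap\RR)$ has at most $k$ elements. Any $k+1$ distinct elements of the inverse limit would have distinct images for small $r$, which proves the bound.
\end{proof}

\section{Singular shrinking solitons and proof of Theorem \ref{Thm:soliton}}
The finiteness in Theorem \ref{Thm:soliton} is a direct consequence of the Covering Theorem. For the sharp bound, we prove a dimensional logarithmic Sobolev inequality on the universal cover by the method of Bakry and \'Emery (cf.\ \cite{BGL}).

\begin{proof}[Proof of Theorem \ref{Thm:soliton}]
Equip $\RR$ with the measure $\mm:=(4\pi)^{-n/2}e^{-f}dg$. Then $\RR$ is locally $\RCD(\frac12,\infty)$. Since $f\geq0$, it is $\qq$-complete for some $\qq>2$ by Lemma \ref{Lem:codim}(a). So the completion $\td X$ of its universal cover is an $\RCD(\frac12,\infty)$ space. On such a space, $e^{cd^2(p,\cdot)}$ is integrable for some $c>0$ (see \cite[Theorem 4.26]{Stu}). In particular, its total measure
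\[ M=|\pi_1(\RR)|\,e^{\mu} \]
is finite. It remains to show that $M\leq1$.

From now on we work on $\td X$, whose Laplacian is given by $\triangle=\triangle_g-\langle\nabla f,\nabla\cdot\rangle$ on $\td\RR$. The soliton equations imply
\[ \triangle f=\frac n2-f,\qquad|\nabla f|^2\leq f. \]
So $f$ grows at most quadratically and $f\in W^{1,2}(\td X)$. By Lemma \ref{Lem:density}(b), we even have $f\in D(\triangle)$.

Let $\varphi\in C^\infty_c(\td\RR)$ with $\int\varphi^2=1$, let $\delta>0$ and consider the probability densities
\[ \rho=\rho_t:=P_t\Big(\frac{\varphi^2+\delta}{1+\delta M}\Big),\qquad w:=\log\rho. \]
The function $\rho$ is smooth on $\td\RR$ and bounded between two positive constants. By (F1), $\rho$ and $\triangle\rho=P_t\triangle\rho_0$ are bounded and Lipschitz. Hence $\rho$ is regular in the sense of (F3), and so is $w$, because $\triangle w=\triangle\rho/\rho-|\nabla\rho|^2/\rho^2$. Set
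\[ \mathcal E(t):=\int\rho w,\qquad I(t):=\int\rho|\nabla w|^2,\qquad m(t):=\int\Big(f-\frac n2\Big)\rho. \]
Then $\mathcal E'=-I$ and $m(t)=e^{-t}m(0)$. As $t\to\infty$ we have $\rho\to1/M$ in $L^2$, and so $\mathcal E\to-\log M$. Using $\partial_tw=\triangle w+|\nabla w|^2$, we compute
\[ I'=\int\Big(\langle\nabla\rho,\nabla|\nabla w|^2\rangle+2\rho\langle\nabla w,\nabla\triangle w\rangle\Big)\leq-I-2\int_{\td\RR}\rho|\nabla^2w|^2. \]
The inequality follows by testing the classical Bochner formula on $\td\RR$ with non-negative, compactly supported $W^{1,2}$-approximations of $\rho$ and applying Fatou's lemma. Next,
\[ \int\rho\,\triangle_gw=\int\rho\,\triangle w+\int\langle\nabla f,\nabla\rho\rangle=-I+m. \]
So the Cauchy--Schwarz inequality gives $I'\leq-I-\frac2n(I-m)^2$. In terms of $J:=e^tI-m(0)$, this reads
\[ J'\leq-\frac2ne^{-t}J^2. \]
If $J(0)>0$, it follows that $J(t)\leq\big(J(0)^{-1}+\frac2n(1-e^{-t})\big)^{-1}$, and therefore
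\[ \mathcal E(0)+\log M=\int_0^\infty I\,dt\leq m(0)+\frac n2\log\Big(1+\frac2nJ(0)\Big). \]
Let $\delta\to0$ and write $m_\varphi:=\int(f-\frac n2)\varphi^2$ and $I_\varphi:=4\int|\nabla\varphi|^2$. We obtain that whenever $I_\varphi>m_\varphi$,
\begin{equation} \label{eq:LSI}
\int\varphi^2\log\varphi^2+\log M\leq m_\varphi+\frac n2\log\Big(1+\frac2n(I_\varphi-m_\varphi)\Big).
\end{equation}

Finally, fix $p\in\td\RR$ and a smooth cutoff function $\chi$ that is supported in a normal neighborhood of $p$ and equal to $1$ near $p$. For $\tau>0$ set
\[ \varphi:=A_\tau^{1/2}\tau^{-n/4}\chi\,e^{-d^2(p,\cdot)/8\tau}, \]
where $A_\tau$ is chosen such that $\int\varphi^2=1$. As $\tau\to0$, we have $A_\tau\to e^{f(p)}$ and
\begin{gather*}
\int\varphi^2\log\varphi^2=f(p)-\frac n2-\frac n2\log\tau+o(1),\\
m_\varphi=f(p)-\frac n2+o(1),\qquad I_\varphi=\frac n{2\tau}(1+o(1)).
\end{gather*}
Inserting this into (\ref{eq:LSI}) yields $\log M\leq0$, as desired.
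\end{proof}

\end{document}
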